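\documentclass[11pt]{article}
\usepackage{hyperref}
\usepackage{mathpazo}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{claim}[theorem]{Claim}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\calF}{\mathcal{F}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bv}{\mathbf{v}}

\begin{document}

\title{{\bf Nearly Exponential Folkman Graphs for Many Colors}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
For integers $k$ and $r$, the Folkman number $f(k,r)$ is the least number of vertices in a $K_{k+1}$-free graph that contains a monochromatic $K_k$ under every coloring of its edges with $r$ colors. We prove that for some absolute constant $c$ and for all $k,r \geq 2$, it holds that $f(k,r) \leq 2^{k \cdot (r \log k)^c}$. It follows that $f(k,r) = 2^{k^{1+o(1)}}$ for every fixed number of colors, and even for $r = k^{o(1)}$. The best previously published upper bound is $2^{O(k^3 \cdot r \log r)}$ (Balogh and Samotij,~Discrete Analysis,~2020). Our graphs are random subgraphs of a graph product, and their analysis relies on containers that admit short descriptions.
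\end{abstract}

\section{Introduction}

For a graph $G$ and integers $k$ and $r$, we write $G \rightarrow (K_k)_r$ if every coloring of the edges of $G$ with $r$ colors contains a monochromatic clique of size $k$. The Ramsey number $R(k,r)$ is the least $n$ for which $K_n \rightarrow (K_k)_r$. A graph $G$ with $G \rightarrow (K_k)_r$ must contain $K_k$, and it is called a \emph{Folkman graph} if it contains no larger clique. Let $f(k,r)$ denote the least number of vertices in a Folkman graph with parameters $k$ and $r$. Throughout the paper, $\log$ stands for the binary logarithm.

If an $n$-vertex graph satisfies $G \rightarrow (K_k)_r$, then so does $K_n$. The classical lower bounds on Ramsey numbers~\cite{Erdos47,Lefmann87} therefore imply that for all $k \geq 3$ and $r \geq 2$,
\begin{equation}\label{eq:lower}
f(k,r) \geq R(k,r) \geq 2^{\Omega(k \cdot r)}.
\end{equation}

Upper bounds are harder to come by. The existence of Folkman graphs was asked about by Erd\H{o}s and Hajnal and was established for two colors by Folkman~\cite{Folkman70} in 1970. His argument does not extend to three colors, and the general case was resolved in 1976 by Ne\v{s}et\v{r}il and R\"odl~\cite{NR76}. Both constructions give bounds of tower type. Doubly exponential bounds were obtained much later by Conlon and Gowers and, for two colors, by R\"odl, Ruci\'nski, and Schacht (see~\cite{RRSweak}). The latter authors~\cite{RRS17} then applied the container method to prove that $f(k,r) \leq 2^{O(k^4 \log k + k^3 r \log r)}$. In 2020, Balogh and Samotij~\cite{BS20} improved this to
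\begin{equation}\label{eq:BS}
f(k,r) \leq 2^{O(k^3 \cdot r \log r)}.
\end{equation}
For a fixed number of colors, \eqref{eq:lower} and~\eqref{eq:BS} place $\log f(k,r)$ between the first and the third power of $k$, and leave open the problem of finding the correct power.

\subsection{Our Contribution}

We solve this problem for every fixed number of colors.

\begin{theorem}\label{thm:main}
There exists a constant $c$ such that for all integers $k \geq 2$ and $r \geq 2$,
\[ f(k,r) \leq 2^{k \cdot (r \log k)^c}.\]
\end{theorem}
\noindent
Since the constant $c$ is absolute, the number of colors may grow with $k$. Together with~\eqref{eq:lower}, the theorem gives the following.

\begin{corollary}\label{cor:main}
If $r \geq 2$ is fixed, or more generally if $2 \leq r \leq k^{o(1)}$, then $f(k,r) = 2^{k^{1+o(1)}}$.
\end{corollary}

For a fixed $r$, the exponent in Theorem~\ref{thm:main} is optimal up to a power of $\log k$. We do not remove this factor. In particular, we do not prove the conjecture of Conlon, Fox, and Sudakov~\cite[Conjecture~3.9]{CFS15} that $f(k,2) \leq 2^{O(k)}$. Our concern is with an arbitrary number of colors.

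The case $r \geq 3$ imposes a constraint that is absent for $r=2$. Suppose that the vertices of $G$ can be split into fewer than $R(k,r-1)$ sets, each of which is $K_k$-free. Using one color inside the sets and the other $r-1$ colors between them, one sees that $G \not\rightarrow (K_k)_r$. For two colors, this only rules out partitions into fewer than $k$ sets, whereas for three colors it rules out partitions into exponentially many. As every neighborhood in a Folkman graph is $K_k$-free, a Folkman graph for three colors cannot be covered by fewer than $R(k,2)$ neighborhoods.

The key idea of our proof is taken from the work of Chawin and Haviv~\cite{CH24} on nearly orthogonal sets. Following Alon and Szegedy~\cite{AS99}, they sample at random from a product, cover all the problematic sets by containers, and apply a union bound over the containers. Their gain comes from the fact that the containers have short descriptions, so that very few of them are needed. We apply this scheme to a different product, with containers for sets that lack monochromatic cliques (see Lemma~\ref{lemma:key}).

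\subsection{Proof Overview}

We build a monochromatic $K_k$ by repeatedly joining two smaller cliques. Consider a complete bipartite graph with sides $A$ and $B$, in which a $1/r$ fraction of the edges are red. Dependent random choice supplies a large subset of $A$ in which every $k$ vertices have many common red neighbors in $B$. Hence, if all large subsets of $A$ and of $B$ contain a red $K_s$, then there is a red $K_{2s}$. Only $O(\log k)$ nested steps of this kind are needed, so it is natural to start from a lexicographic power of a triangle-free graph. There, every edge is labeled by the first coordinate on which its endpoints differ, and the edges with a given label form a union of complete bipartite graphs.

Different labels may favor different colors, so we need many more than $\log k$ labels, and this creates cliques that are too large. To destroy them, we keep from each side of a complete bipartite graph only a random part, called a \emph{block}. A block is defined by an equation of the form $z = h(\omega)$, where $z$ and $\omega$ are two coordinates and $h$ is a hash function. Every edge changes $z$, so a block spans no edge that preserves $\omega$. We can thus prescribe which labels survive inside the blocks of each label. The prescription comes from a configuration of points and lines in $\mathbb{Z}^3$. It guarantees that no clique has more than $k$ vertices, while every $r$-coloring of the labels has a monochromatic sequence of labels from which $K_k$ can be assembled.

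It remains to show that the blocks inherit monochromatic cliques from the sets they are sampled from. This is the main difficulty, because the coloring is chosen after the hash functions. We would like to place every subset of a block that lacks red cliques inside a container that lacks them too. If the blocks sample all the containers accurately, then a large such subset gives rise to a large container, which the induction will forbid. However, the containers depend on the entire coloring. A union bound over all colorings would force us to square the size of the graph at every step.

As in~\cite{CH24}, the remedy is to economize on the descriptions of the containers. We measure the abundance of cliques by a game, whose outcome can be estimated from a small sample. Along every line in the direction of $\omega$, membership in a container is then decided by the edges to a short list of reference vertices, through a Boolean function from a short fixed list. Both lists are much shorter than the list of hash functions. As a result, each label multiplies the number of vertices by a factor of only $2^{k \cdot (r \log k)^{O(1)}}$.

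\subsection{Related Work}

Randomized graph products were introduced by Berman and Schnitger~\cite{BS92} and developed by Feige~\cite{Feige97}. The container method goes back to Kleitman and Winston~\cite{KW82} and was extended to hypergraphs in~\cite{BMS15,ST15}. The proofs in~\cite{RRS17,BS20} apply it to the edges of a binomial random graph. We apply it to sets of vertices, and we prove the container statement that we need from scratch.

Closest in spirit is the work of Arag\~ao, Campos, Dahia, Filipe, and Marciano~\cite{ACDFM25} on induced Ramsey numbers. Conlon, Fox, and Sudakov~\cite[Problem~3.5]{CFS15} had asked whether these numbers are at most $2^{k^{1+o(1)}}$ for every fixed number of colors, and an exponential bound was proved in~\cite{ACDFM25}. That proof runs an induction over all large sets of vertices and uses containers for sets in which the copies of a graph are not well distributed. Our induction follows this pattern, with the game serving as the notion of being well distributed. The host graph in~\cite{ACDFM25} is $G(n,1/2)$, whose clique number is not controlled exactly.

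Handling one family of bipartite graphs at a time is a feature of the partite construction of Ne\v{s}et\v{r}il and R\"odl~\cite{NR81}. The random marking of lines in Lemma~\ref{lemma:lines} is an ordered version of the construction of vertex Folkman graphs by Dudek and R\"odl~\cite{DR10}. The use of incidence geometry to obtain partial orders that are hard to color is inspired by Suk and Tomon~\cite{SukT21}.

\subsection{Outline}
Section~\ref{sec:prelim} collects notation and standard tools. In Section~\ref{sec:containers}, we introduce the game and prove the container lemma. In Section~\ref{sec:folkman}, we construct the graphs and prove Theorem~\ref{thm:main}.

\section{Preliminaries}\label{sec:prelim}

We write $[n] = \{1,\ldots,n\}$. The \emph{density} of a set $A$ in a nonempty finite set $C$ is $\mu_C(A) = |A \cap C|/|C|$. A function to $[q]$ is \emph{balanced} if it attains all values equally often. For a product $X = \prod_{i \in I} \Sigma_i$, a set $F \subseteq I$, and a point $x \in X$, the \emph{$F$-cell} of $x$ is the set of points of $X$ that agree with $x$ on all coordinates outside $F$.

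We use Hoeffding's inequality~\cite{Hoeffding63} in the following form. If $m$ terms are sampled without replacement from a finite list of numbers in $[0,1]$, then their average differs from that of the list by more than $\eps$ with probability at most $2 e^{-2\eps^2 m}$.

\begin{claim}\label{claim:sample}
Let $E$ be a subset of a product set $C$. Form a subproduct $Y$ by replacing at most $d$ specified factors of $C$ with independent uniformly random subsets of size $m$. Then the probability that $|\mu_Y(E) - \mu_C(E)| > \eps$ is at most $2d \cdot e^{-2\eps^2 m/d^2}$.
\end{claim}
\begin{proof}
Replace the factors one at a time. Conditioned on the earlier choices, Hoeffding's inequality shows that a step changes the density of $E$ by more than $\eps/d$ with probability at most $2e^{-2\eps^2 m/d^2}$.
\end{proof}

The next statement is a weak form of the bound of Erd\H{o}s on off-diagonal Ramsey numbers.

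\begin{theorem}[\cite{Erdos61}]\label{thm:Erdos}
For every sufficiently large $q$, there exists a triangle-free graph on $q$ vertices with independence number at most $q^{2/3}$.
\end{theorem}

Finally, we need a standard instance of dependent random choice (see~\cite{FS11}).

\begin{lemma}\label{lemma:DRC}
Let $t \geq 2$ be an integer with $t^2 \geq k \log n$, and put $\gamma = (4r)^{-t}$. Consider a bipartite graph with nonempty sides $A$ and $B$, where $|A| \leq n$, that has at least $|A||B|/(2r)$ edges. Then there exists $A' \subseteq A$ with $|A'| \geq \gamma |A|$, such that every nonempty set of at most $k$ vertices of $A'$ has at least $\gamma|B|$ common neighbors.
\end{lemma}
\begin{proof}
Let $A'$ be the common neighborhood of $t$ independent uniformly random vertices of $B$. By convexity, the expectation of $|A'|$ is at least $(2r)^{-t}|A|$. Let $b$ be the number of $k$-tuples of vertices of $A'$, with repetitions allowed, that have fewer than $\gamma|B|$ common neighbors. The expectation of $b$ is at most $n^k \gamma^t \leq (2r)^{-t^2} \leq \frac{1}{2}(2r)^{-t}$. Hence some choice satisfies $|A'| - b|A| \geq \frac{1}{2}(2r)^{-t}|A| \geq \gamma|A|$, and for this choice $b=0$.
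\end{proof}

\section{Containers with Short Descriptions}\label{sec:containers}

\subsection{The Clique Game}

A \emph{clique game} is specified by a product set $C$, a family $\calF$ of sets of coordinates, a graph $H$ on the vertex set $C$, and an integer $s \geq 1$. It lasts $N = 3s-2$ rounds. A \emph{position} is a sequence of at most $N$ points of $C$. At the empty position, the only \emph{admissible} cell is $C$. At any other position, the admissible cells are the $F$-cells of its entries, for $F \in \calF$.

The game is played with a set $A \subseteq C$ and a threshold $\theta>0$. In each round, Builder names an admissible cell $C'$, and her opponent forbids a set of density smaller than $\theta$ in $C'$. Builder then appends to the position a point of $A \cap C'$ that was not forbidden in this round, and she loses if there is none. After $N$ rounds, she wins if some $s$ entries of the position form a clique in $H$.

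Equivalently, the set $\calW(A,\theta)$ of winning positions is defined by backward induction. A position of length $N$ belongs to it if some $s$ of its entries form a clique. A shorter position $\bv$ belongs to it if some admissible cell $C'$ satisfies
\begin{equation}\label{eq:winning}
\mu_{C'} \big( \{ x \in A \mid (\bv,x) \in \calW(A,\theta) \} \big) \geq \theta.
\end{equation}
This definition applies to all positions, whether or not they can arise in play. We say that $A$ is \emph{$\theta$-rich} if the empty position is winning, and \emph{$\theta$-poor} otherwise. Richness is preserved when $A$ or $\calF$ is enlarged and when $\theta$ is decreased. A rich set contains a clique of size $s$. For $s=1$, a set is $\theta$-rich exactly when its density is at least $\theta$.

If all members of $\calF$ are contained in a set $F$, then the game can also be played \emph{inside} an $F$-cell, by letting that cell take the role of $C$.

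\begin{claim}\label{claim:union}
Suppose that all members of $\calF$ are contained in $F$. If $A \cap C'$ is $\theta$-poor inside $C'$ for every $F$-cell $C'$, then $A$ is $\theta$-poor.
\end{claim}
\begin{proof}
Once a first point is chosen, the play never leaves its $F$-cell. Thus the winning first moves in $A$ have density smaller than $\theta$ in every $F$-cell, and therefore also in $C$.
\end{proof}

\subsection{Hash Functions}

The following union bound gives hash functions that sample well every set with a short description.

\begin{lemma}\label{lemma:hash}
Let $q \leq D$ be powers of two with $D \geq 2$, and put $\Omega = [D^5]$ and $M = D^7$. Let $\calG$ be a family of at most $2^D$ Boolean functions on $\{0,1\}^D$. Then there exist balanced functions $h_1,\ldots,h_M : \Omega \rightarrow [q]$ with the following property. For every map $\tau : \Omega \rightarrow \{0,1\}^D$, all but at most $M/D$ indices $w \in [M]$ satisfy
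\[ \big| \mu_{h_w^{-1}(a)}(E) - \mu_\Omega(E) \big| \leq 1/D \]
simultaneously for all $a \in [q]$ and all sets $E = \{\omega \mid g(\tau(\omega))=1\}$ with $g \in \calG$.
\end{lemma}
\begin{proof}
Choose the functions independently and uniformly among the balanced ones, and fix $\tau$. By Hoeffding's inequality, a given index fails with probability at most $2q \cdot 2^D \cdot e^{-2D^3/q} \leq 2^{-2D}$. Hence the probability that at least $M/D$ indices fail is at most $2^M \cdot 2^{-2M} = 2^{-M}$. There are only $2^{D^6} < 2^M$ maps $\tau$.
\end{proof}

\subsection{A Key Lemma}

We now show that if all large subsets of a set are rich, then this remains true within almost every block. Note that the hash functions are fixed before the graph is given.

\begin{lemma}\label{lemma:key}
Let $m$ be a sufficiently large power of two, let $q \leq m$ be a power of two, and let $d \leq m^{1/10}$ be a positive integer. Put $D = m^{3d}$, $\Omega = [D^5]$, and $M = D^7$. There exist balanced functions $h_1,\ldots,h_M : \Omega \rightarrow [q]$ for which the following holds.

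Let $C = \Sigma_1 \times \cdots \times \Sigma_{d'}$, where $d' \leq d$, $\Sigma_1 = \Omega$, and every $|\Sigma_i|$ is a multiple of $m$ not exceeding $qM$. Let $z : C \rightarrow [q]$ be a function that does not depend on the first coordinate, and put
\[ V_w = \{ x \in C \mid h_w(x_1) = z(x) \}.\]
Consider a clique game on $C$ with $N \leq m^{1/10}$ rounds, in which every member of $\calF$ contains the coordinate $1$. Let $\alpha,\theta \in [m^{-1/10},1]$ and $K \geq 8q/\alpha$. Let $U \subseteq C$ be a set all of whose subsets of density at least $\alpha/4$ in $C$ are $K\theta$-rich. Then all but at most $M/m$ indices $w$ satisfy that
\begin{enumerate}
\item\label{itm:density} $|\mu_{V_w}(U) - \mu_C(U)| \leq 1/m$, and
\item\label{itm:rich} every set $L \subseteq U \cap V_w$ with $\mu_{V_w}(L) \geq \alpha$ is $\theta$-rich.
\end{enumerate}
\end{lemma}

\begin{proof}
We first define the descriptions, then construct the containers, and finally bound their size.

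\paragraph{The descriptions.}
Consider any game as in the statement. A \emph{fiber} is a $\{1\}$-cell. Every admissible cell is a union of fibers. A \emph{box} is a set $B = \Omega \times Y_2 \times \cdots \times Y_{d'}$, where $Y_i \subseteq \Sigma_i$ has size $m$. A \emph{core} of $B$ is a set $Y = Y_1 \times Y_2 \times \cdots \times Y_{d'}$, where $Y_1 \subseteq \Omega$ has size $m$. For positions with entries in $B$, define $\calW^Y(A,\eta)$ like $\calW(A,\eta)$, but with the density in~\eqref{eq:winning} taken in $C' \cap Y$. Identify $Y$ with $[m]^{d'}$ coordinate by coordinate. Let $\tau_Y(x) \in \{0,1\}^{m^d}$ record which points of $Y$ are adjacent to $x$ in $H$, padded with zeros.

Fix a position $\bv$ of length smaller than $N$ with entries in $Y$, and let $x$ range over one fiber of $B$. The cells admissible at $(\bv,x)$ do not depend on $x$, and all later moves are taken from $Y$. Hence, whether $(\bv,x) \in \calW^Y(A,\eta)$ is a Boolean function of $\tau_Y(x)$. This function is determined by the following data:
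\begin{itemize}
\item the parameters $d'$, $\calF$, and $s$,
\item the graph $H[Y]$ and the set $A \cap Y$, viewed on $[m]^{d'}$,
\item the position $\bv$ and the fiber, and
\item the threshold $\eta$, rounded up to a multiple of $m^{-d}$.
\end{itemize}
These data take at most $m^{2d}/2 + O(m^d)$ bits. So there is a family $\calG_0$ of at most $2^{m^{2d}}$ Boolean functions on $\{0,1\}^{m^d}$, depending only on $m$ and $d$, that contains all such functions as well as the zero function.

View a string in $\{0,1\}^D$ as a bit $b$, followed by $m^d$ strings $\tau_1,\ldots,\tau_{m^d}$ of length $m^d$ and by padding. Let $\calG$ consist of the indicator functions of the conditions
\[ b = 1 \mbox{~~and~~} g_i(\tau_i) = 0 \mbox{~for all~} i \in [m^d], \]
where $g_1,\ldots,g_{m^d} \in \calG_0$. Then $|\calG| \leq 2^D$. We take $h_1,\ldots,h_M$ from Lemma~\ref{lemma:hash}, applied to $\calG$.

\paragraph{The containers.}
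Now fix the game and the set $U$. For every index $w$ that violates Item~\ref{itm:rich}, fix a $\theta$-poor set $L_w \subseteq U \cap V_w$ with $\mu_{V_w}(L_w) \geq \alpha$, and initialize $A_w = U$. We shrink the sets $A_w$ in stages. An index $w$ is \emph{active} as long as $A_w$ is $K\theta$-rich. Each stage is based on the next claim, in which the boxes and cores are common to all indices.

\begin{claim}\label{claim:stage}
There is a partition of $C$ into boxes, each equipped with a core, with the following property. For every active $w$ and every box $B$ with core $Y$, there exist a union of fibers $C'$ that meets $B$ and a set $E \subseteq C' \cap B$, such that
\[ \mu_{C' \cap B}(A_w \cap E) \geq K\theta/2 \mbox{~~~~and~~~~} \mu_{C' \cap B}(L_w \cap E) \leq 2\theta, \]
and such that on every fiber of $B$, the indicator of $E$ equals $g \circ \tau_Y$ for some $g \in \calG_0$.
\end{claim}

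To prove the claim, put $\eps = \theta/(3N)$, and put $\eta_i = K\theta - 2i\eps$ for $0 \leq i \leq N$. For an active $w$ and a position $\bv$ of length smaller than $N$, omit the index $w$ from the notation and define
\[ E_i(\bv) = \{ x \mid (\bv,x) \in \calW(A,\eta_i) \} \mbox{~~~~and~~~~} E^*(\bv) = \{ x \mid (\bv,x) \in \calW(L,\theta) \}.\]
Call the sets $A \cap E_i(\bv)$, $L \cap E_i(\bv)$, and $L \cap E^*(\bv)$, over all $w$, $\bv$, and $i$, the \emph{test sets}.

Independently for every $i \geq 2$, partition $\Sigma_i$ uniformly at random into numbered parts of size $m$. Also choose a uniformly random set $Y_1 \subseteq \Omega$ of size $m$. This partitions $C$ into boxes with cores. Fix a test set, a cell $C'$, and the numbers of the parts that make up a box. Restrict the free coordinates of $C'$ to the corresponding factors, either of the box or of its core. By Claim~\ref{claim:sample}, this changes the density of the test set by more than $\eps$ with probability at most $2d \cdot e^{-2\eps^2m/d^2} \leq e^{-\Omega(m^{2/5})}$. Since $\log|C| \leq 22 d^2 \log m$, the number of such events is $2^{O(N d^2 \log m)} \leq 2^{O(m^{3/10}\log m)}$. We may therefore fix a choice for which none of them occurs. Then for every box $B$ with core $Y$ and every cell $C'$ that meets $B$ and is a union of fibers,
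\begin{equation}\label{eq:test}
\mbox{the densities of a test set in $C' \cap B$ and in $C' \cap Y$ are within $\eps$ of its density in $C'$.}
\end{equation}

Fix an active $w$ and a box $B$ with core $Y$. For positions with entries in $B$ and for every $i<N$, we have
\begin{equation}\label{eq:sandwich}
\calW(A,\eta_i) \subseteq \calW^Y(A,\eta_i-\eps) \subseteq \calW(A,\eta_{i+1}).
\end{equation}
Indeed, the three sets agree on positions of length $N$. For a shorter position $\bv$, the two inclusions follow by backward induction, applying~\eqref{eq:test} to $A \cap E_i(\bv)$ and to $A \cap E_{i+1}(\bv)$ respectively.

Call a position of length $i$ with entries in $Y$ \emph{critical} if it lies in $\calW(A,\eta_i)$ but not in $\calW(L,\theta)$. The empty position is critical, and no position of length $N$ is. Let $\bv$ be a longest critical position, and let $i<N$ be its length. There is a cell $C'$, admissible at $\bv$, with $\mu_{C'}(A \cap E_i(\bv)) \geq \eta_i$. Define
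\[ E = \{ x \in C' \cap B \mid (\bv,x) \in \calW^Y(A,\eta_i-\eps) \}.\]
This set has the required form on every fiber of $B$, where the zero function is used for the fibers outside $C'$. By~\eqref{eq:sandwich}, it contains $E_i(\bv) \cap C' \cap B$. So~\eqref{eq:test} yields that $\mu_{C' \cap B}(A \cap E) \geq \eta_i - \eps \geq K\theta/2$.

For the other inequality, the maximality of $\bv$ implies that $Y \cap E_{i+1}(\bv) \subseteq E^*(\bv)$. Moreover, $\mu_{C'}(L \cap E^*(\bv)) < \theta$, because $\bv \notin \calW(L,\theta)$. By~\eqref{eq:sandwich}, we have $E \subseteq E_{i+1}(\bv)$, and three applications of~\eqref{eq:test} give
\[ \mu_{C' \cap B}(L \cap E) \leq \mu_{C' \cap Y}(L \cap E_{i+1}(\bv)) + 2\eps \leq \mu_{C' \cap Y}(L \cap E^*(\bv)) + 2\eps \leq \theta + 3\eps \leq 2\theta.\]
This proves Claim~\ref{claim:stage}.

In a stage, we apply the claim and remove from every active $A_w$ the sets $E$ of all boxes. The set $C' \cap B$ contains a fiber, so its size is at least $m^{1-d}|B|$. Hence a stage removes at least $\theta m^{1-d}|C| \geq m^{-d}|C|$ points from every active $A_w$. After at most $m^d$ stages, all the sets $A_w$ are thus $K\theta$-poor. Every removed set $E$ satisfies $|L_w \cap E| \leq (4/K) \cdot |A_w \cap E|$, and the removed parts of $A_w$ are pairwise disjoint. Using $|V_w| = |C|/q$, we obtain that at the end,
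\begin{equation}\label{eq:keep}
|L_w \setminus A_w| \leq \frac{4|C|}{K} \leq \frac{\alpha |V_w|}{2}, \mbox{~~~~and thus~~~~} \mu_{V_w}(A_w) \geq \frac{\alpha}{2}.
\end{equation}

\paragraph{The size of the containers.}
Identify each fiber with $\Omega$. For a point $x$ of a given fiber, let $\tau(x) \in \{0,1\}^D$ list the bit that indicates whether $x \in U$, followed by the strings $\tau_Y(x)$ for the cores $Y$ assigned to this fiber in the successive stages, padded with zeros. The map $\tau$ does not depend on $w$. On this fiber, the indicator of $U$ and that of every $A_w$ have the form $g \circ \tau$ with $g \in \calG$, and $V_w$ coincides with $h_w^{-1}(a)$ for some $a \in [q]$.

By Lemma~\ref{lemma:hash}, every fiber has at most $M/D$ exceptional indices. By Markov's inequality, all but at most $M/m$ indices are exceptional for at most an $m/D$ fraction of the fibers. Let $w$ be such an index. Since $V_w$ meets all fibers in the same number of points, averaging over the fibers shows that the densities of $U$ in $V_w$ and in $C$ differ by at most $(m+1)/D \leq 1/m$. This gives Item~\ref{itm:density}. If $w$ violated Item~\ref{itm:rich}, then the same estimate would apply to $A_w$, and~\eqref{eq:keep} would give $\mu_C(A_w) \geq \alpha/2 - 1/m \geq \alpha/4$. This is impossible, because $A_w$ is a $K\theta$-poor subset of $U$.
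\end{proof}

\section{Folkman Graphs}\label{sec:folkman}

In this section, we prove Theorem~\ref{thm:main}. Fix integers $k,r \geq 2$. The symbol $\sigma$ always denotes a \emph{side}, that is, one of the signs $-$ and $+$.

\subsection{The Labels}

We begin by specifying how $K_k$ is split into smaller cliques.

\begin{claim}\label{claim:nodes}
There exist \emph{nodes} $0,1,\ldots,J$, where $J = O(\log k)$, with sizes $s(j)$ satisfying $s(0)=1$ and $s(J)=k$, where every $j \in [J]$ has children $j^-,j^+ \in \{0,\ldots,j-1\}$, such that the following holds. Put $\Delta(0) = \emptyset$ and $\Delta(j) = \{j\} \cup \Delta(j^-) \cup \Delta(j^+)$. Then for every $j \in [J]$,
\begin{enumerate}
\item\label{itm:sizes} $s(j) = s(j^-)+s(j^+)$, where $s(j^-) \leq \lfloor k/2 \rfloor$ and $s(j^+) \leq \lceil k/2 \rceil$, and
\item\label{itm:disjoint} the sets $\Delta(j^-)$ and $\Delta(j^+)$ are either equal or disjoint.
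\end{enumerate}
\end{claim}
\begin{proof}
Define a chain of nodes for every size $s \geq 1$ as follows. The only node of size $1$ is $0$. A node of even size $s$ has a single node of size $s/2$ as both of its children. A node $j$ of odd size $s \geq 3$ has $j^- = 0$, and its child $j^+$ has size $s-1$. The chain for $s$ has at most $2\log s$ nonzero nodes. Take chains for $\lfloor k/2 \rfloor$ and for $\lceil k/2 \rceil$ that share only the node $0$, and add a root whose children are their top nodes, in this order. Number the nodes so that children precede their parents. The children of a node other than the root have size at most $\lceil k/2 \rceil - 1 \leq \lfloor k/2 \rfloor$, and both items follow.
\end{proof}

Observe that $i \in \Delta(j)$ implies $\Delta(i) \subseteq \Delta(j)$ and $s(i) \leq s(j)$. We next construct the labels.

\begin{lemma}\label{lemma:lines}
Put $\rho = 4rJ^2$. There exist a set $P$ of $27\rho^6$ \emph{labels} with a partial order $<$, a family of chains in $P$ called \emph{lines}, and a map $\nu_\ell : \ell \rightarrow [J]$ for every line $\ell$, such that
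\begin{enumerate}
\item\label{itm:linear} every label lies on exactly $\rho$ lines, and two distinct labels lie on at most one common line,
\item\label{itm:convex} if $p_0 < p_1 < \cdots < p_a$, every two consecutive labels in this sequence lie on a common line, and $p_0$ and $p_a$ lie on a line $\ell$, then the whole sequence lies on $\ell$, and
\item\label{itm:mono} for every $r$-coloring of $P$, some line $\ell$ contains labels $p_1 < \cdots < p_J$ of the same color with $\nu_\ell(p_j) = j$ for all $j \in [J]$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $P = [3\rho] \times [3\rho^2] \times [3\rho^3]$, and write $u<p$ if the first coordinate of $u$ is smaller than that of $p$. For $e \in [\rho]$, put $g_e = (1,e,e^2)$. The lines of direction $e$ are the sets $P \cap (p + \mathbb{Z} g_e)$ with $p \in P$, where lines of different directions are regarded as distinct. Item~\ref{itm:linear} is clear. For Item~\ref{itm:convex}, let $e$ be the direction of $\ell$, and consider the linear function $\lambda(x) = e^2 x_1 - 2e x_2 + x_3$, which satisfies $\lambda(g_{e'}) = (e-e')^2$. Every step of the sequence is a positive multiple of some $g_{e'}$, and $\lambda(p_a - p_0) = 0$. Hence all steps have direction $e$.

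Choose all the values $\nu_\ell(p)$ independently and uniformly from $[J]$, and fix a set $A \subseteq P$ with $|A| \geq |P|/r$. The number of lines of direction $e$ equals the number of labels $p$ with $p - g_e \notin P$, which is at most $|P|/\rho$. On each line, split the labels of $A$ into groups of size $2J^2$, discarding fewer than $2J^2$ of them. In each direction, at most $|P|/(2r)$ labels are discarded, so at least $|P|/\rho$ groups are formed. Altogether there are at least $|P|$ groups.

In a sequence of independent uniform elements of $[J]$, the expected time until $1,2,\ldots,J$ appears as a subsequence is $J^2$. By Markov's inequality, a group contains this subsequence with probability at least $1/2$, and distinct groups are independent. So the probability that all groups fail is at most $2^{-|P|}$. There are fewer than $2^{|P|}$ sets $A$, and every $r$-coloring has a color class of size at least $|P|/r$. Item~\ref{itm:mono} follows.
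\end{proof}

For a line $\ell$, a label $p \in \ell$, and a node $j$, put
\[ S(\ell,p,j) = \{ u \in \ell \mid u < p \mbox{~and~} \nu_\ell(u) \in \Delta(j) \}.\]
The labels that will survive on side $\sigma$ of the label $p$ are those in
\[ S^\sigma(p) = \bigcup_{\ell \ni p} S(\ell,p,\nu_\ell(p)^\sigma).\]
Let $\prec$ be the transitive closure of the relation $u \in S^-(p) \cup S^+(p)$. It is a strict partial order, since $u \prec p$ implies $u<p$.

\begin{claim}\label{claim:convex}
Let $p \in \ell$ and $j = \nu_\ell(p)$. If $u' \in S(\ell,p,j^\sigma)$ and $u' \preceq u \prec p$, then $u \in S(\ell,p,j^\sigma)$.
\end{claim}
\begin{proof}
There is a sequence from $u'$ through $u$ to $p$, in which every label belongs to $S^- \cup S^+$ of its successor. By Items~\ref{itm:linear} and~\ref{itm:convex} of Lemma~\ref{lemma:lines}, the sequence lies on $\ell$, and each of its steps is due to $\ell$. Therefore $\nu_\ell(u) \in \Delta(j^{\sigma'})$ for some side $\sigma'$, and $\nu_\ell(u') \in \Delta(\nu_\ell(u)) \subseteq \Delta(j^{\sigma'})$. Thus $\Delta(j^{\sigma'})$ meets $\Delta(j^\sigma)$, and by Claim~\ref{claim:nodes} the two sets are equal.
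\end{proof}

\subsection{The Construction}

Let $c_0$ be a sufficiently large absolute constant, and define
\[ d = 3|P|+1, \qquad T = r\rho(J+1)|P|, \qquad t = \lceil c_0 \cdot k d^2 J T \log r \rceil, \]
\[ \gamma = (4r)^{-t}, \qquad \beta = \Big( \frac{\gamma}{32T} \Big)^T.\]
Let $q$ be the least power of two with $q \geq \beta^{-6}$, and put
\[ m = q^{20J+60} \mbox{~~~~and~~~~} \theta_j = q^{-2j-4} \mbox{~~for~} 0 \leq j \leq J+1.\]
Note that $\theta_{J+1} = m^{-1/10}$, and that $d$, $3k$, and $T$ are at most $2^t \leq q \leq m^{1/10}$. Let $\Omega$, $M$, and $h_1,\ldots,h_M$ be given by Lemma~\ref{lemma:key} for $m$, $q$, and $d$. Let $\Gamma$ be a triangle-free graph on $[q]$ as in Theorem~\ref{thm:Erdos}. Its independence number is at most $q^{2/3} < \beta q/16$.

The vertex set $X$ of our graph is a product with the following $d$ coordinates.
\begin{itemize}
\item A coordinate $0$ with values in $[q] \times [M]$. Its first component is denoted by $z(x)$. The second component only serves to make the number of values divisible by $m$.
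\item For every label $p$, a coordinate $p$ with values $(\zeta_p(x),w_p(x)) \in [q] \times [M]$.
\item For every label $p$ and side $\sigma$, a coordinate $(p,\sigma)$ with values $\omega_p^\sigma(x) \in \Omega$.
\end{itemize}
Put $n = |X| \leq (qM)^d \leq m^{22d^2}$. We have $\log q = O(Tt \log r)$, and hence $\log n = O(d^2 J T t \log r)$, where the hidden constants do not depend on $c_0$. For a large enough $c_0$, it follows that
\begin{equation}\label{eq:n}
\log n \leq t^2/k = O \big( k \cdot (d^2 J T \log r)^2 \big) \leq k \cdot (r \log k)^{O(1)}.
\end{equation}

For a label $p$, let $F_p$ consist of the coordinate $0$, the coordinates $u \in P$ with $u \prec p$, and the coordinates $(p',\sigma)$ for which some $u \in S^\sigma(p') \cup \{p'\}$ satisfies $u \preceq p$. In particular, $(p,\sigma) \in F_p$ and $p \notin F_p$. For all labels $u \prec p$, it holds that
\begin{equation}\label{eq:nested}
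F_u \cup \{u\} \subseteq F_p, \mbox{~~~~and~~~~} (p,\sigma) \in F_u \Longleftrightarrow u \in S^\sigma(p).
\end{equation}
The inclusion and the implication from right to left hold by definition. Conversely, if $(p,\sigma) \in F_u$, then some $u' \in S^\sigma(p)$ satisfies $u' \preceq u$, and Claim~\ref{claim:convex} gives $u \in S^\sigma(p)$.

We define the graph $G$ on $X$ by joining $x$ and $y$ with an edge of label $p$ whenever
\begin{enumerate}
\item[(a)] $x$ and $y$ agree on all coordinates outside $F_p \cup \{p\}$,
\item[(b)] $\zeta_p(x) < \zeta_p(y)$, and these two values are adjacent in $\Gamma$,
\item[(c)] $z(x) \neq z(y)$, and
\item[(d)] $z(x) = h_{w_p(y)}(\omega_p^-(x))$ and $z(y) = h_{w_p(x)}(\omega_p^+(y))$.
\end{enumerate}
The label of an edge is unique, as it is the $\prec$-largest coordinate in $P$ on which the endpoints differ.

\subsection{The Clique Number}

\begin{claim}\label{claim:split}
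Let $Q$ be a clique of $G$ with $|Q| \geq 2$. There exist a label $p$ and a partition of $Q$ into nonempty sets $Q^-$ and $Q^+$, such that the edges between them have label $p$, and the edges inside $Q^\sigma$ have labels in $S^\sigma(p)$.
\end{claim}
\begin{proof}
Let $p$ be $\prec$-maximal among the labels of the edges of $Q$. If two vertices of $Q$ differ on the coordinate $p$, then the label $u$ of their edge satisfies $p \preceq u$, so it equals $p$. Since $\Gamma$ is triangle-free, the coordinate $p$ takes exactly two values on $Q$. These values split $Q$ into sets $Q^-$ and $Q^+$, where $Q^-$ has the smaller value of $\zeta_p$, and all edges between the sets have label $p$.

Let $x,x' \in Q^\sigma$ be joined by an edge of label $u$, and pick a vertex $y$ in the other set. Comparing both $x$ and $x'$ to $y$ shows that they agree outside $F_p$, so $u \prec p$. They both satisfy the equation $z = h_{w_p(y)}(\omega_p^\sigma)$, and $z(x) \neq z(x')$. Hence they differ on the coordinate $(p,\sigma)$, which must then belong to $F_u$. By~\eqref{eq:nested}, we conclude that $u \in S^\sigma(p)$.
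\end{proof}

\begin{lemma}\label{lemma:clique}
The graph $G$ is $K_{k+1}$-free.
\end{lemma}
\begin{proof}
We first show, by induction on $|Q|$, that if all labels of a clique $Q$ lie on a line $\ell$ and are mapped by $\nu_\ell$ into $\Delta(j)$, then $|Q| \leq s(j)$. This is trivial for $|Q|=1$. Otherwise, apply Claim~\ref{claim:split} and put $i = \nu_\ell(p) \in \Delta(j)$. The labels inside $Q^\sigma$ lie in $\ell \cap S^\sigma(p) = S(\ell,p,i^\sigma)$. By induction, $|Q| \leq s(i^-)+s(i^+) = s(i) \leq s(j)$.

Now let $Q$ be any clique with $|Q| \geq 2$, and apply Claim~\ref{claim:split}. Suppose that $|Q^\sigma| \geq 2$. Let $u$ be the label that the same claim provides for $Q^\sigma$, and let $\ell$ be the line through $u$ and $p$. Every label $u'$ inside $Q^\sigma$ satisfies $u' \preceq u \prec p$ and belongs to $S(\ell',p,\nu_{\ell'}(p)^\sigma)$ for some line $\ell'$ through $p$. Claim~\ref{claim:convex} implies that $u \in \ell'$, so $\ell' = \ell$. By the previous paragraph, $|Q^\sigma| \leq s(\nu_\ell(p)^\sigma)$. Item~\ref{itm:sizes} of Claim~\ref{claim:nodes} now gives $|Q^-| \leq \lfloor k/2 \rfloor$ and $|Q^+| \leq \lceil k/2 \rceil$, and these bounds also hold for a side of size $1$. Hence $|Q| \leq k$.
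\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}

Fix a coloring of the edges of $G$ with $r$ colors. With a set $S$ of labels, a node $j$, and a color $c$, we associate the clique game on $X$ in which
\[ \calF = \{ F_u \mid u \in S \} \cup \{ F_u \cup \{u\} \mid u \in S \}, \]
the graph $H$ consists of the edges of color $c$, and $s = s(j)$. A set is \emph{rich for} $(S,j,c)$ if it is $\theta_j$-rich in this game, and it is \emph{poor for} $(S,j,c)$ otherwise. A \emph{type} is a triple of the form $(S(\ell,p,j),j,c)$. There are at most $T$ types.

We start with $U = X$ and repeat the following step as long as possible. If $U$ is rich for some type, but a subset of $U$ of size at least $\gamma|U|/(32T)$ is poor for it, then we replace $U$ by this subset. Subsets of poor sets are poor, so there are at most $T$ steps. The final set $U$ satisfies $\mu_X(U) \geq \beta$, and
\begin{equation}\label{eq:stable}
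\mbox{if $U$ is rich for a type, then so is every subset of $U$ of size at least $\gamma|U|/(32T)$.}
\end{equation}
Since $\beta \geq \theta_0$, the set $U$ is rich for all types with $j=0$. The next lemma joins two cliques into one.

\begin{lemma}\label{lemma:step}
For every label $p$, there is a color $c = \chi(p)$ with the following property. Let $\ell$ be any line through $p$, and put $j = \nu_\ell(p)$. If $U$ is rich for $(S(\ell,p,j^\sigma),j^\sigma,c)$ for both sides $\sigma$, then $U$ is rich for
\[ \big( S(\ell,p,j^-) \cup S(\ell,p,j^+) \cup \{p\},\, j,\, c \big).\]
\end{lemma}

\begin{proof}
In this proof, a \emph{cell} is an $F_p$-cell and a \emph{frame} is an $(F_p \cup \{p\})$-cell. Each frame consists of $qM$ cells, indexed by the values $(\zeta,w)$ of the coordinate $p$. Call a type \emph{$\sigma$-relevant} if $U$ is rich for it and its set of labels is contained in $S^\sigma(p)$. The types with node $0$ are relevant on both sides. By~\eqref{eq:nested}, the game of a $\sigma$-relevant type can be played inside any cell, and all members of its family $\calF$ contain the coordinate $(p,\sigma)$.

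\paragraph{Good cells.}
Call a cell $C$ \emph{defective} for a relevant type if some subset of $U \cap C$ of size at least $\gamma|U \cap C|/8$ is poor for this type inside $C$. Choose one such subset in each defective cell. By Claim~\ref{claim:union}, their union is poor for the type, so by~\eqref{eq:stable} its size is smaller than $\gamma|U|/(32T)$. Hence the cells that are defective for a given type contain at most $|U|/(4T)$ points of $U$.

Call $C$ \emph{good} if it is not defective for any relevant type and $\mu_C(U) \geq \mu_X(U)/2$. The good cells contain at least $|U|/4$ points of $U$. Thus at least a $\beta/4$ fraction of the cells are good.

\paragraph{Good blocks.}
For a good cell $C$, a side $\sigma$, and an index $w \in [M]$, consider the block
\[ V^\sigma_w(C) = \{ x \in C \mid z(x) = h_w(\omega_p^\sigma(x)) \}.\]
For every $\sigma$-relevant type, with node $i$, say, apply Lemma~\ref{lemma:key} to the set $U \cap C$, with $(p,\sigma)$ as the first coordinate and with
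\[ \theta = \theta_{i+1}, \qquad K = q^2, \qquad \alpha = \gamma \cdot \mu_C(U)/2.\]
Here $\alpha \geq \gamma\beta/4 \geq \beta^2$, so $\alpha \geq m^{-1/10}$ and $K \geq 8q/\alpha$. Since $K\theta = \theta_i$, the hypothesis on $U \cap C$ holds because $C$ is not defective. It follows that for all but at most $TM/m$ indices $w$, the block $V = V_w^\sigma(C)$ satisfies that
\begin{enumerate}
\item[(i)] $\mu_V(U) \geq \mu_C(U)/2 \geq \beta/4$, and
\item[(ii)] for every $\sigma$-relevant type with node $i$, every subset of $U \cap V$ of size at least $\gamma|U \cap V|$ is $\theta_{i+1}$-rich inside $C$ in the game of this type.
\end{enumerate}
We call such a block \emph{good}.

\paragraph{Good pairs.}
Let $C^-$ and $C^+$ be cells of the same frame, indexed by $(\zeta,w)$ and $(\zeta',w')$. We call $(C^-,C^+)$ a \emph{good pair} if both cells are good, the values $\zeta<\zeta'$ are adjacent in $\Gamma$, and the blocks $V^- = V^-_{w'}(C^-)$ and $V^+ = V^+_w(C^+)$ are good.

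In at least a $\beta/8$ fraction of the frames, at least a $\beta/8$ fraction of the cells are good. In such a frame, at least $\beta q/16$ values $\zeta$ index at least $\beta M/16$ good cells each, and two of these values are adjacent in $\Gamma$. They give at least
\[ (\beta M/16)^2 - 2TM^2/m \geq \beta^2M^2/512 \]
good pairs. Therefore, the good pairs make up at least a $\beta^3/(2^{12}q^2) \geq r q^{-3}$ fraction of all ordered pairs of cells in a common frame.

For a good pair, put $A = U \cap V^-$ and $B = U \cap V^+$. By the definition of $G$, points $x \in A$ and $y \in B$ are adjacent unless $z(x)=z(y)$. As the hash functions are balanced, $z$ is uniformly distributed on every block. So by~(i), the number of nonadjacent pairs is at most $|V^-||V^+|/q \leq |A||B|/2$. Hence some color appears on at least $|A||B|/(2r)$ edges between $A$ and $B$, and we assign one such color to the pair. Let $c = \chi(p)$ be the color assigned most often, and call the good pairs of this color \emph{useful}. They make up at least a $q^{-3}$ fraction of the ordered pairs of cells in a common frame. Notice that $c$ does not depend on a line.

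\paragraph{Builder's strategy.}
Let $\ell$ and $j$ be as in the statement. For each side $\sigma$, the type $(S(\ell,p,j^\sigma),j^\sigma,c)$ is $\sigma$-relevant. At least a $q^{-3}/2$ fraction of the cells $C^-$ form a useful pair $(C^-,C^+)$ with at least a $q^{-3}/2$ fraction of the cells $C^+$ of their frame. All cells in useful pairs are good, so $U$ has density at least $\beta/2$ in each of them. Moreover, $q^{-3}\beta/4 \geq \theta_0 \geq \theta_j$. Builder can thus use the first round to pick a point $x \in U$ in such a cell $C^-$. In the second round, she names the frame of $x$ and picks a point $y \in U$ in a cell $C^+$ for which $(C^-,C^+)$ is useful. From now on, both $C^-$ and $C^+$ are admissible.

Let $A$ and $B$ be the sets associated with this pair. By~\eqref{eq:n}, Lemma~\ref{lemma:DRC} applies to the edges of color $c$ between them, and it yields a set $A' \subseteq A$ with $|A'| \geq \gamma|A|$. Since $j^-<j$, we have $\theta_{j^-+1} \geq \theta_j$. By~(ii), Builder can spend the next $3s(j^-)-2$ rounds on a winning strategy for $A'$ inside $C^-$. She obtains a clique $Q^- \subseteq A'$ of color $c$ and size $s(j^-)$.

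The set $B'$ of points of $B$ that are joined in color $c$ to all of $Q^-$ satisfies $|B'| \geq \gamma|B|$. By~(ii) again, she can spend the next $3s(j^+)-2$ rounds on a winning strategy for $B'$ inside $C^+$. She obtains a clique $Q^+ \subseteq B'$ of color $c$ and size $s(j^+)$. The union $Q^- \cup Q^+$ is a clique of color $c$ and size $s(j)$, and exactly $3s(j)-2$ rounds have been played.
\end{proof}

We can now derive the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By~\eqref{eq:n} and Lemma~\ref{lemma:clique}, the graph $G$ is $K_{k+1}$-free and has at most $2^{k \cdot (r \log k)^{O(1)}}$ vertices. Given an $r$-coloring of its edges, let $U$ be as above, and let $\chi$ be the coloring of the labels from Lemma~\ref{lemma:step}. By Lemma~\ref{lemma:lines}, there are a color $c$, a line $\ell$, and labels $p_1<\cdots<p_J$ on $\ell$, such that $\chi(p_j)=c$ and $\nu_\ell(p_j)=j$ for all $j$. Put
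\[ S_j = S(\ell,p_j,j^-) \cup S(\ell,p_j,j^+) \cup \{p_j\}.\]
We show by induction on $j \in [J]$ that $U$ is rich for $(S_j,j,c)$. Let $i$ be a child of $j$. If $i=0$, then $U$ is rich for $(S(\ell,p_j,i),i,c)$, as noted after~\eqref{eq:stable}. If $i \geq 1$, then the same follows from the induction hypothesis, because $p_i<p_j$ implies that $S_i \subseteq S(\ell,p_j,i)$. Lemma~\ref{lemma:step} now completes the inductive step.

For $j=J$, we find that $U$ contains a clique of color $c$ and size $s(J)=k$. Hence $G \rightarrow (K_k)_r$, as required.
\end{proof}

\begin{remark}
Substituting $d = O(r^6J^{12})$ and $T = O(r^8J^{15})$ in~\eqref{eq:n} gives
\[ \log f(k,r) \leq O \big( k \cdot r^{40} \cdot \log^2 r \cdot \log^{80} k \big).\]
These exponents have not been optimized. For large $k$, the bound improves on~\eqref{eq:BS} whenever $r \leq k^{1/20}$. Our argument does not decide whether $\log f(k,r)$ is nearly linear in $k$ and $r$ simultaneously.
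\end{remark}

\end{document}
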